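\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[letterpaper,margin=1.1in]{geometry}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\renewcommand{\epsilon}{\varepsilon}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\X}{\mathbf X}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
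\newcommand{\fm}{\mathfrak m}
\newcommand{\Blue}{\mathsf{blue}}
\newcommand{\Red}{\mathsf{red}}
\newcommand{\fl}{\mathsf{fl}}
\newcommand{\Vtop}{\mathcal V_{\mathsf{top}}}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\vol}{vol}

\title[Ising and Potts interfaces above a hard floor]{The exact height of Ising and Potts interfaces\\ above a hard floor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the $q$-state Potts model, $q\ge2$, in a cube of side $n$ in $\Z^d$, $d\ge3$, whose bottom face is blue and whose other faces are red. For $d=3$ and low temperature, Chen, Gheissari and Lubetzky placed the interface between heights $(1-\epsilon_\beta)\xi^{-1}\log n$ and $\xi^{-1}\log n$, where $\xi$ is a connectivity rate, and conjectured that the upper bound is sharp. We show that at low temperature the interface occupies a single height $m^{-1}\log n+O(1)$, where $m$ is the inverse correlation length. Since $m>\xi$, the conjecture fails for every $q$. More precisely, the height jumps from $h-1$ to $h$ at a critical side length $n_h\approx 2(d-1)\beta e^{mh}$. The critical window has bounded width if $d=3$, and contains at most one value of $n$ if $d\ge4$. We also prove that the blue phase reaches height $(1-o(1))m^{-1}\log n$ at every temperature.
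\end{abstract}

\maketitle

\section{Introduction}

The $q$-state Potts model at inverse temperature $\beta>0$ on a finite set $\Lambda\subset\Z^d$ gives a coloring $\sigma:\Lambda\to\Z_q$ the probability
\[
\mu(\sigma)\propto\exp\Big(-\beta\sum_{x\sim y}\one_{\{\sigma_x\ne\sigma_y\}}\Big).
\]
The sum is over the nearest-neighbor edges meeting $\Lambda$, and a boundary condition fixes the colors outside $\Lambda$. For $q=2$ this is the Ising model. We call the color $0$ \emph{blue} and the color $1$ \emph{red}, and write $\cL_k=\Z^{d-1}\times\{k\}$ for the $k$th layer. Our subject is the measure $\mu_n^\fl$ on $\Lambda_n=\{1,\ldots,n\}^d$ whose boundary condition is blue on $\cL_{\le0}$ (the \emph{hard floor}) and red on the rest of $\Lambda_n^c$.

Identify a site $x$ with the cube $\prod_i[x_i-1,x_i]$, and call the $(d-1)$-dimensional faces of these cubes \emph{plaquettes}. The height of a plaquette is the last coordinate of its midpoint. To \emph{fill} a set of sites is to add to it the finite components of its complement. The interface $\cI_\Blue$ consists of the plaquettes bordering $\Lambda_n$ that separate the filled blue cluster of the floor from its complement. The interface $\cI_\Red$ is defined likewise from the red boundary.

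Without a floor, such an interface is rigid at low temperature, by the work of Dobrushin~\cite{Dob} and its extensions. A floor pushes it upward, since a higher interface has more room to fluctuate. This \emph{entropic repulsion} was established for height functions by Bricmont, El Mellouki and Fr\"ohlich~\cite{BEF}. For the Solid-On-Solid (SOS) model, Caputo et al.~\cite{CLMST14,CLMST16} showed that the surface forms a plateau at one of two heights. For the Ising model, Fr\"ohlich and Pfister~\cite{FP} proved that the height diverges, without a rate. Gheissari and Lubetzky~\cite{GL} treated the Ising interface above a \emph{soft} floor, where the interface is only conditioned to stay positive. The hard floor is more delicate, because it also suppresses bubbles under the interface, and this produces an attraction that competes with the repulsion.

The closest work to ours is by Chen, Gheissari and Lubetzky~\cite{CGL}. Take $d=3$, and let $\xi$ be the exponential rate, in the infinite-volume red phase, of a connection from a point to a distant plane in the complement of the infinite red cluster. Put $h_n^*=\lfloor\xi^{-1}\log n\rfloor$. They proved that for $q\ge2$ and large $\beta$, with high probability all but $\epsilon_\beta n^2$ plaquettes of $\cI_\Blue$ and $\cI_\Red$ have height in $[(1-\epsilon_\beta)h_n^*,h_n^*]$, where $\epsilon_\beta\to0$ as $\beta\to\infty$. They conjectured that the upper bound is sharp.

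\subsection{Main results}
Let $\eta_x=\one_{\{\sigma_x\text{ is blue}\}}$, and let $\mu^\Blue_{\Z^d}$ be the infinite-volume blue measure. Its density of blue sites and its inverse correlation length are
\begin{equation}\label{eq:m}
\theta=\mu^\Blue_{\Z^d}(\eta_0),\qquad m=-\lim_{k\to\infty}\frac1k\log\Cov^\Blue_{\Z^d}(\eta_0,\eta_{ke_d}).
\end{equation}
The limit exists for every $\beta>0$ (see \S\ref{sec:monotone}). Given $\epsilon$, let $\cF_h$ be the event that all but at most $\epsilon n^{d-1}$ plaquettes of $\cI_\Blue\cup\cI_\Red$ have height exactly $h$.

\begin{theorem}\label{thm:main}
Fix $d\ge3$, $q\ge2$ and $0<\epsilon<\frac12$. There exist $c,\beta_0>0$ such that for every $\beta\ge\beta_0$ there are integers $n_h$ with the following properties for all large $h$. First,
\[
1-\epsilon\le\frac{n_h}{2(d-1)\beta e^{mh}}\le1+\epsilon .
\]
Second, if $n_h<n<n_{h+1}$ and $r=\min\{n-n_h,\,n_{h+1}-n\}$, then
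\[
\mu_n^\fl(\cF_h)\ge1-\exp(-c\beta\, r\,n^{d-3}).
\]
Third, if $n=n_h$, then $\mu_n^\fl(\cF_{h-1}\cup\cF_h)\ge1-\exp(-c\beta n^{d-2})$.
\end{theorem}

In particular, with high probability the interface lies at a single height, which is $\lfloor m^{-1}\log n\rfloor$ or one less. The next statement shows that this is below $h_n^*$ by order $\log n$. The conjecture of~\cite{CGL} is therefore false for every $q\ge2$.

\begin{proposition}\label{prop:rate}
Fix $d\ge3$ and $q\ge2$. As $\beta\to\infty$,
\[
e^{-m}=e^{-2(d-1)\beta}\big(1+(q-2)e^{-\beta}-(q-1)e^{-2\beta}+O(e^{-3\beta})\big).
\]
For $d=3$ we have $m-\xi\ge(q-1)e^{-2\beta}-O(e^{-3\beta})$, which is positive for large $\beta$.
\end{proposition}

The lower bound on the height, with the same constant $1/m$, needs no assumption on the temperature. Let $b_k$ be the fraction of blue sites in the $k$th layer of the box. Let $\Vtop$ be the set of sites of the box joined to the red boundary by open edges in the coupled random-cluster configuration (see~\cite{Gri} for this coupling).

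\begin{theorem}\label{thm:all}
Fix $d\ge3$, $q\ge2$, any $\beta>0$, and $\epsilon>0$. There exists $C$ such that for all $1\le k\le n$ and $x>0$,
\[
\mu_n^\fl(b_k\le\theta-x)\le\exp\big(Cn^{d-2}-C^{-1}x\,n^{d-1}e^{-(m+\epsilon)k}\big),\qquad
\E|\Vtop\cap\cL_k|\le Cn^{d-2}e^{(m+\epsilon)k}.
\]
\end{theorem}

Thus, for every $a<1/m$, with high probability each layer below height $a\log n$ has blue density at least $\theta-o(1)$, and the boundary of $\Vtop$ has only $o(n^{d-1})$ plaquettes below that height.

\begin{remark}
For $d=3$, Theorem~\ref{thm:main} determines the height with probability $1-o(1)$ as soon as $r\to\infty$. For $d\ge4$ it does so whenever $n$ is not one of the $n_h$. For comparison, the critical window of the $(2+1)$-dimensional SOS model was bounded by $o(n)$ in~\cite{CLMST16}, and Chen and Lubetzky~\cite{CL} recently obtained $n^{1/2+o(1)}$ for the Discrete Gaussian and related height functions.
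\end{remark}

\begin{remark}
We prove no upper bound on the height at intermediate temperatures. We also do not show that $n_he^{-mh}$ converges for fixed $\beta$.
\end{remark}

\subsection{Further prior work and proof ideas}
Basuev~\cite{Bas} established layering for the half-space Ising model in a small bulk field; see~\cite{ADM} for a boundary field. The competition between attraction and repulsion in two dimensions is studied in~\cite{IST}.

Lower bounds on the height are usually obtained by lifting the interface, as in~\cite{BEF,CGL}. We raise the floor instead. Let $B$ be the event that the lowest layer is entirely blue. Conditioning on $B$ reproduces the model one layer higher, and the red boundary lowers the probability of $B$ only by a factor $\exp(-O(n^{d-2}))$. Correlation inequalities carry this information upward at rate $m$, which proves Theorem~\ref{thm:all} (Section~\ref{sec:all}). The use of the FKG property of the fuzzy Potts model~\cite{Cha,Hag} in this problem comes from~\cite{CGL}.

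At low temperature we show that a non-blue site fixed in layer $k$ lowers $\log\P(B)$ by nearly $e^{-mk}$ (Section~\ref{sec:tubes}). The influence travels along thin tubes, as in the analysis of truncated correlations by Bricmont and Fr\"ohlich~\cite{BF}. The attraction to the floor enters through the negative terms of the cluster expansion. It contributes at every step of the tube, which is why it changes the rate and not only a prefactor.

For the upper bound we follow the plan of~\cite{CGL}: we compare with a rigid interface whose boundary condition changes color at height $h$, and weigh a large deviation against the cost of the floor (Section~\ref{sec:dob}). Here the floor stays hard throughout. Inserting the upper bound for level $h+1$ into the lower bound for level $h$ then excludes the coexistence of two heights (Section~\ref{sec:single}).

Finally, the partition function restricted to either height is log-convex in the length of the box. Together with a gluing estimate, this turns bounds of precision $\epsilon\beta n^{d-2}$ into a bound on the effect of lengthening the box by a single unit (Section~\ref{sec:window}).

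\section{A lower bound at all temperatures}\label{sec:all}

In this section $\beta>0$ is arbitrary. We collect the monotonicity tools, bound the cost of raising the floor, and prove Theorem~\ref{thm:all}.

\subsection*{Notation}
Intervals are sets of integers, and connectivity of sites is nearest-neighbor unless stated otherwise. Set
\[
u=e^{-\beta},\qquad\kappa=2d-2,\qquad\kappa'=4d-6\ge\kappa+2,\qquad\alpha=\tfrac{d-2}{d-1}.
\]
We allow the base $Q=[1,\ell]\times[1,n]^{d-2}$ with any $n/2\le\ell\le2n$. Its edge boundary has size $|\partial Q|$, which is $\kappa n^{d-2}$ when $\ell=n$. Let
\[
\Lambda=Q\times[1,n],\qquad\Lambda^+=Q\times[0,n],\qquad\cC=Q\times\Z,\qquad B=\{Q\times\{0\}\text{ is blue}\}.
\]
We write $\mu^\fl$ and $\nu^\fl$ for the measures on $\Lambda$ and $\Lambda^+$ with a blue bottom face and red other faces. Thus
\[
\mu^\fl=\nu^\fl(\,\cdot\mid B).
\]
The measure on $D$ with all-blue boundary is $\mu_D^\Blue$, and $\nu^\Blue=\mu^\Blue_{\Lambda^+}$. The measure $\mu^h$ on $\cC$ has boundary condition blue on $\cL_{\le h}$ and red on $\cL_{>h}$. Measures on $\cC$ are limits of those on $Q\times[-M,M]$, and we use finite-volume facts for them without further comment.

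\subsection{Monotonicity in the fuzzy Potts model}\label{sec:monotone}

\begin{lemma}\label{lem:mono}
Consider the Potts model on a finite graph. In \textup{(a)--(c)}, the boundary condition uses only blue and red.
\begin{enumerate}[(a)]
\item The law of $\eta$ satisfies the FKG lattice condition. Hence it is positively associated, also after fixing some coordinates of $\eta$ or adding a field.
\item Recoloring the whole red boundary blue multiplies this law by an increasing function.
\item For any set $S$ and site $y$, both $\P(S\text{ is red}\mid\eta)$ and $\P(y\in\Vtop\mid\eta)$ decrease in $\eta$.
\item Among all boundary conditions, all-blue maximizes the probability that $S$ is blue.
\end{enumerate}
\end{lemma}

\begin{proof}
Without a boundary, (a) is due to Chayes~\cite{Cha}; see also~\cite{Hag}. In general, contract the blue and red boundaries to vertices $v_0$ and $v_1$. By color symmetry, the law of $\eta$ is obtained by conditioning on $\eta_{v_0}=1$ and $\eta_{v_1}=0$. This gives (a), and comparing with $\eta_{v_1}=1$ gives (b).

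Given $\eta$, the open edges among the non-blue sites form a random-cluster model with parameter $q-1\ge1$, which increases stochastically with the non-blue set. Given also these edges, a non-blue set $S$ is red with probability $(q-1)^{-j}$, where $j$ counts the clusters that meet $S$ and miss $v_1$. This gives (c).

For (d), the random-cluster marginal is the wired measure conditioned on a decreasing event. Given the edges, $S$ is blue with probability at most $q^{-j}$, where now $j$ counts the clusters that meet $S$ and miss the boundary. This function is increasing, and for the all-blue boundary there is equality and no conditioning.
\end{proof}

The lemma also holds with the two colors exchanged. By (a) and (c), fixing further sites to be blue stochastically enlarges the blue set and shrinks the red set, and fixing them to be red does the opposite. In particular, the blue set grows and the red set shrinks when we enlarge the box above the floor, or when we replace $\mu^\fl$ by $\mu^h(\cdot\mid B)$ with $0\le h\le n$.

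The next inequality goes back to Graham~\cite{Gra} for Ising spins.

\begin{lemma}\label{lem:three}
Under the FKG lattice condition, any increasing $f,g$ and any site $y$ satisfy $\Cov(f,g)\ge\Cov(f,\eta_y)\Cov(\eta_y,g)$.
\end{lemma}

\begin{proof}
Since $\eta_y$ takes two values, $\Cov(f,g)=\E\Cov(f,g\mid\eta_y)+\Cov(f,\eta_y)\Cov(\eta_y,g)/\Var(\eta_y)$. All the covariances are nonnegative, and $\Var(\eta_y)\le1$.
\end{proof}

For neighbors $x,y$, with a blue boundary and any fields in $[0,1]$, we also have
\begin{equation}\label{eq:nn}
\Cov(\eta_x,\eta_y)\ge c(\beta,q,d)>0.
\end{equation}
Indeed, by FKG the covariance is at least the mean of the conditional covariance given the other coordinates of $\eta$, and the latter is nonnegative. With probability bounded below, all other neighbors of $x$ and $y$ are blue. The odds ratio of $(\eta_x,\eta_y)$ is then $(1+(q-2)u)/((q-1)u^2)>1$. By Lemma~\ref{lem:three} and \eqref{eq:nn}, the covariance in \eqref{eq:m} is positive and supermultiplicative in $k$. So $m\in[0,\infty)$ exists.

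\subsection{The cost of raising the floor}
Let $Z_M$ be the partition function on $Q\times[1,M]$ with the floor boundary condition. Let $Z'_M$ be the one with a monochromatic boundary, and put $R_M=Z_M/Z'_M$. Recoloring the floor red shows that
\begin{equation}\label{eq:R}
u^{|Q|}\le R_M\le u^{-|Q|}.
\end{equation}

\begin{lemma}\label{lem:lift}
We have $\displaystyle\log\frac{\nu^\Blue(B)}{\nu^\fl(B)}\le\beta|\partial Q|+\frac1n\log\big(u^{-|Q|}R_{n+1}\big)\le C_d\,\beta n^{d-2}$.
\end{lemma}

\begin{proof}
Since $\nu^\fl(B)=u^{|\partial Q|}Z_n/Z_{n+1}$ and $\nu^\Blue(B)=Z_n'/Z'_{n+1}$, the left side equals $\beta|\partial Q|+\log(R_{n+1}/R_n)$. Consider the floor measure on $Q\times[1,M+1]$, $M\ge2$. By Lemma~\ref{lem:mono}(a),(c), the events that the lowest layer is blue and that the highest layer is red are negatively correlated. This says that $Z_{M-1}Z_{M+1}\le Z_M^2$. With an all-blue boundary, the events that these two layers are blue are positively correlated, so $Z'_{M-1}Z'_{M+1}\ge(Z'_M)^2$. Thus $\log R_M$ is concave, and $\log(R_{n+1}/R_n)\le\frac1n\log(R_{n+1}/R_1)$. Now apply \eqref{eq:R}.
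\end{proof}

\subsection{Carrying the bound upward}

\begin{proof}[\textbf{\emph{Proof of Theorem~\ref{thm:all}}}]
We prove the theorem for every base $Q$ as above. Constants may depend on $\beta$ and $\epsilon$. Let $\nu_t^\Blue$ and $\nu_t^\fl$ be the measures tilted by $\exp(t\sum_{x\in Q\times\{0\}}\eta_x)$. For a nonempty event $A$ that is decreasing in $(\eta_y)_{y\in\Lambda}$, set
\[
\Delta_t(y)=\nu_t^\Blue(\eta_y)-\nu_t^\fl(\eta_y\mid A).
\]
By Lemma~\ref{lem:mono}(b), $\Delta_t(y)=\Cov_t(\eta_y,F)$ for an increasing function $F$, where $\Cov_t$ refers to $\nu_t^\Blue$. In particular $\Delta_t\ge0$. Differentiating the two Laplace transforms in $t$ and using Lemma~\ref{lem:lift},
\[
\int_0^\infty\sum_{x\in Q\times\{0\}}\Delta_t(x)\,dt=\log\frac{\nu^\Blue(B)}{\nu^\fl(B\mid A)}\le Cn^{d-2}-\log\mu^\fl(A).
\]
Fix $t\in[0,1]$ at which the integrand is at most the right side.

Choose $L$ with $\Cov^\Blue_{\Z^d}(\eta_0,\eta_{Le_d})>e^{-(m+\epsilon)L}$. Suppose that the box of radius $r$ around $y$ lies in $\Lambda$. On this box, the law of $\eta$ under $\nu_t^\Blue$ lies stochastically between $\mu^\Blue_{\Z^d}$ and the blue measure of the box. So for a large fixed $r$ we get $\Cov_t(\eta_y,\eta_{y+Le_d})\ge e^{-(m+\epsilon)L}$. Chain these bounds, and boundedly many copies of \eqref{eq:nn}, by Lemma~\ref{lem:three}. For $k\le n/2$, and $x\in Q\times\{0\}$ at distance more than $r$ from the sides, this gives
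\[
\Delta_t(x)\ge\Cov_t(\eta_x,\eta_{x+ke_d})\,\Delta_t(x+ke_d)\ge C^{-1}e^{-(m+\epsilon)k}\Delta_t(x+ke_d).
\]
Only $O(n^{d-2})$ columns are left out, so
\begin{equation}\label{eq:layer}
\sum_{y\in Q\times\{k\}}\Delta_t(y)\le Ce^{(m+\epsilon)k}\big(n^{d-2}-\log\mu^\fl(A)\big).
\end{equation}
For $k>n/2$ this is trivial. If $A=\{b_k\le\theta-x\}$, the left side is at least $x|Q|$, which proves the first claim.

For the second claim let $A$ be the sure event, and regard the field as an extra coupling to the bottom face. Given $\Vtop$, the remaining edges follow a random-cluster measure dominated by the wired one. Hence $\nu_t^\fl(\eta_y)\le\nu_t^\Blue(\eta_y)\,\nu_t^\fl(y\notin\Vtop)$. As $\nu_t^\Blue(\eta_y)\ge1/q$, we get $\nu_t^\fl(y\in\Vtop)\le q\Delta_t(y)$. By Lemma~\ref{lem:mono}(a),(c), conditioning on $B$ only lowers this probability. So \eqref{eq:layer} gives the second claim.
\end{proof}

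\section{Interaction with the floor and identification of the rate}\label{sec:tubes}

Our goal here is to compute how sites fixed at a given height affect the probability of $B$. From now on $\delta\in(0,1)$ is a fixed parameter, $L=\lceil1/\delta\rceil$, and $\beta$ is large in terms of $d,q,\delta$. Constants $C$ and $O(\cdot)$ depend only on $d,q,\delta$.

\subsection{Contours and clusters}
For $\sigma:\Z^d\to\Z_q$, let $\partial\sigma$ be the set of plaquettes separating different colors. Two plaquettes are adjacent if they share a $(d-2)$-dimensional face. The four plaquettes dual to the edges of a lattice square are mutually adjacent. So the restriction of the gradient of $\sigma$ to a connected component of $\partial\sigma$ is again a gradient. Applied to an indicator function, this shows that the boundary of a set is connected whenever the set and its complement are.

A \emph{contour} is a nonzero, finitely supported $\gamma:\Z^d\to\Z_q$ with $\partial\gamma$ connected. Two contours are \emph{compatible} if $\partial\gamma\cup\partial\gamma'$ is disconnected. If $D$ is finite and $D^c$ is connected, each coloring supported in $D$ is uniquely a sum of pairwise compatible contours supported in $D$. Thus $\mu_D^\Blue$ is a hard-core gas of contours with weights $u^{|\partial\gamma|}$. We will modify this gas in two ways.

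\begin{definition}\label{def:env}
Let $D$ be $\Lambda^+$ or $\cC$. An \emph{environment} $\cE$ is one of the following.
\begin{enumerate}[(I)]
\item A set $P\subset\cL_{\ge1}$ of \emph{pinned} sites, and a set $S\subset P\cap D$ of \emph{sources} with colors $\tau_s\ne0$. For each source $s$ we require that $s-e_d\notin P$, and that for some $1\le i\le L$ the sites $s+e_1,\ldots,s+ie_1$ are pinned and the last is not a source. A contour is allowed if its support avoids $P$, and its energy is
\[
E(\gamma)=|\partial\gamma|-\sum_{s\in S}\big(\one_{\{\gamma(s-e_d)\ne0\}}+\one_{\{\gamma(s-e_d)=\tau_s\}}\big).
\]
\item A set $Y$ of parallel, vertex-disjoint edges whose lowest endpoints lie in one layer $\cL_i$, $i\ge1$, each edge being declared open or closed. A contour is allowed if none of its plaquettes is dual to an open edge of $Y$. Its energy $E(\gamma)$ is the number of its plaquettes not dual to an edge of $Y$.
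\end{enumerate}
The measure $\mu_D^\cE$ is the gas of allowed contours supported in $D$, with weights $u^{E(\gamma)}$.
\end{definition}

In case (I), if $P\cup D^c$ is connected, $\mu_D^\cE$ is the Potts model on $D\setminus P$ in which the edge going down from a source $s$ sees the color $\tau_s$ and all other boundary edges see blue. In case (II), it is $\mu_D^\Blue$ conditioned on the random-cluster states of the edges of $Y$.

Call a plaquette \emph{vertical} if it separates two sites of the same layer, and \emph{horizontal} otherwise. Let $V(\gamma)$ be the number of vertical plaquettes of $\gamma$.

\begin{lemma}\label{lem:energy}
Every allowed contour satisfies $V(\gamma)\le E(\gamma)$ and $|\partial\gamma|\le(2L+1)E(\gamma)$.
\end{lemma}

\begin{proof}
Split $\supp\gamma$ into maximal vertical segments. Each has its own top and bottom plaquettes in $\partial\gamma$. In case (II), the edges of $Y$ crossed by $\partial\gamma$ meet distinct segments. So the uncharged plaquettes number at most half the horizontal ones, which gives both claims.

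In case (I), call a source $s$ active if $\gamma(s-e_d)\ne0$. If there are $a$ active sources, then $a$ segments end under one; let $b$ count the other segments. Then $E\ge V+2b$. From an active source, move in direction $e_1$ to the first site $s'$ that is not an active source. This takes at most $L$ steps, and $s'$ is pinned. If $\gamma(s'-e_d)=0$, we have found a vertical plaquette of $\gamma$. Otherwise we have found the top of one of the $b$ segments. Hence $a\le L(V+b)\le LE$, and $|\partial\gamma|\le E+2a$.
\end{proof}

A \emph{cluster} $\X$ is a finite multiset of contours whose incompatibility graph is connected. With $n_\gamma$ the multiplicities and $E(\X)=\sum n_\gamma E(\gamma)$, its weight is
\[
\Phi(\X)=\frac{u^{E(\X)}}{\prod_\gamma n_\gamma!}\sum_{G}(-1)^{|G|},
\]
where $G$ runs over the edge sets of the connected spanning subgraphs of that graph. A cluster \emph{contains} a site, or a plaquette, if it lies in $\supp\gamma$, or in $\partial\gamma$, for some $\gamma\in\X$. It \emph{meets} a layer if it contains a site of that layer.

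We use the cluster expansion in the following form (\cite{KP}, \cite[Ch.~5]{FV}). Suppose the contour weights $w$, possibly complex, satisfy $\sum_{\gamma'}|w(\gamma')|e^{|\partial\gamma'|}\le|\partial\gamma|$ for every $\gamma$, the sum being over $\gamma'$ incompatible with $\gamma$. Then the logarithm of the partition function is the sum of the cluster weights, and $\sum_{\X\ni\gamma}|\Phi(\X)|\le|w(\gamma)|e^{|\partial\gamma|}$. At most $C^k$ contours with $k$ plaquettes contain a given site or plaquette. So by Lemma~\ref{lem:energy} the hypothesis holds at some fixed $u_0>0$, in every environment. Since $\Phi(\X)$ is a monomial in $u$, for any site or plaquette $z$,
\begin{equation}\label{eq:KP}
\sum_{\X\text{ containing }z,\ E(\X)\ge r}|\Phi(\X)|\le(Cu)^r\qquad(r\ge1).
\end{equation}
Also, whenever $\mu_D^\cE$ is a Potts measure as described above,
\begin{equation}\label{eq:Psi}
-\log\mu_D^\cE(B)=\Psi(\cE):=\sum_{\X\text{ in }D\text{ meeting }\cL_0}\Phi_\cE(\X).
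\end{equation}

\subsection{Renewal structure of long clusters}
The layers met by a cluster form an interval. Call $\cL_l$ a \emph{cut layer} of $\X$ if $\sum_\gamma n_\gamma|\supp\gamma\cap\cL_l|=1$. A finite subset of $\Z^{d-1}$ with at least two sites has at least $\kappa'$ boundary edges. So a cut layer carries $\kappa$ vertical plaquettes, and any other layer met by $\X$ carries at least $\kappa'$, counted with multiplicity.

Let $\cL_l$ be a cut layer, with cut site $v\in\supp\gamma$. Every other contour lies strictly above or strictly below $\cL_l$, and those above are compatible with those below. The restrictions $\gamma^+$ and $\gamma^-$ of $\gamma$ to $\cL_{\ge l}$ and $\cL_{\le l}$ are contours, because the vertical faces of $v$ form a connected set. A contour above is compatible with $\gamma$ if and only if it is compatible with $\gamma^+$, and likewise below. Thus $\X$ corresponds bijectively to a pair of clusters $(\X^+,\X^-)$, lying in $\cL_{\ge l}$ and $\cL_{\le l}$, with the same cut site and the same color there. The sum over $G$ factorizes at the vertex $\gamma$, so
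\begin{equation}\label{eq:factor}
\Phi_\cE(\X)=\Phi_\cE(\X^+)\cdot u^{-2d}\,\Phi_\emptyset(\X^-).
\end{equation}
This holds provided that $\cE$ \emph{lies above $\cL_l$}, meaning that its pinned sites and edges are in $\cL_{\ge l}$ and its sources are in $\cL_{>l}$.

Write $\X(y)=\sum_\gamma n_\gamma\gamma(y)\in\Z_q$. Let $g(\X)$ be any one of the three functions
\begin{equation}\label{eq:g}
\one_{\{\X\text{ meets }\cL_0\}},\qquad\one_{\{\X\text{ meets }\cL_0\text{ and lies in }\cL_{\ge0}\}},\qquad|\{y\in\cL_0:\X(y)\ne0\}|.
\end{equation}
For $j\ge1$ set $t_j=u^{-2d}\sum_\X g(\X)\Phi_\emptyset(\X)$. The sum is over the clusters in $\cL_{\le j}$ that have cut layer $\cL_j$, with a given cut site and a given color there.

This sum does not depend on the color. Permuting the non-blue colors within one contour changes neither its energy nor its compatibilities, which settles the first two cases. In the third case, list clusters as ordered tuples and average over independent such permutations of the contours not containing the cut site. A sum of independent uniform nonzero elements of $\Z_q$ takes all nonzero values with equal probability, so the average of $g$ depends only on the supports.

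\begin{lemma}\label{lem:renewal}
There exists $\rho=u^\kappa\big(1+(q-2)u-(q-1)u^2+O(u^3)\big)$ such that, for each $g$ in \eqref{eq:g}, $t_j=(1+O(u))\rho^j$ uniformly in $j\ge1$.
\end{lemma}

\begin{proof}
Split a cluster at its highest cut layer among $\cL_1,\ldots,\cL_{j-1}$. Since $g(\X)=g(\X^-)$, \eqref{eq:factor} gives
\[
t_j=\sum_{k=1}^{j-1}a_kt_{j-k}+r_j .
\]
Here $r_j$ collects the clusters with no such cut layer. The coefficient $a_k$ is the sum of $u^{-2d}\Phi_\emptyset$ over the clusters spanning $k+1$ layers, with a given top site and color, whose only cut layers are the top and bottom ones.

A cluster counted in $a_1$ has two sites. If one is directly under the other, they form either one contour, with total weight $u^{4d-2}+(q-2)u^{4d-1}$, or two incompatible contours, with total weight $-(q-1)u^{4d}$. If their cubes share only a $(d-2)$-face, these two options cancel. Hence
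\[
a_1=u^\kappa\big(1+(q-2)u-(q-1)u^2\big).
\]
For $k\ge2$ there are at least $2\kappa+\kappa'(k-1)$ vertical plaquettes. There are also horizontal ones at the top, at the bottom, and between the top two layers, since the second layer is not a cut layer. By \eqref{eq:KP}, $|a_k|\le(Cu)^{\kappa+1+\kappa'(k-1)}$. In the same way, using $g\le E$, we get $|r_j|\le(Cu)^{\kappa+\kappa'(j-1)}$. Moreover $r_1=u^\kappa(1+O(u))$, the main term being a monochromatic vertical domino.

By the intermediate value theorem, the equation $\rho=\sum_{k\ge1}a_k\rho^{1-k}$ has a solution $\rho=a_1+O(u^{\kappa+3})$. Put $\bar a_k=\sum_{i>k}a_i\rho^{-i}$, so that $\bar a_0=1$ and $\sum_{k\ge1}|\bar a_k|=O(u^3)$. Dividing the recursion by $\rho^j$ and summing it from $1$ to $j$ gives
\[
\sum_{k=0}^{j-1}\bar a_k\,t_{j-k}\,\rho^{-(j-k)}=\sum_{i=1}^jr_i\rho^{-i}=1+O(u).
\]
The claim follows by induction on $j$.
\end{proof}

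\subsection{The effect of an environment on the floor}
Let $\widehat D=\Z^d$ if $D=\cC$, and $\widehat D=\cL_{\ge0}$ if $D=\Lambda^+$. The \emph{rim} is the set of $x\in D\cap\cL_{\ge0}$ with $\dist(x,\widehat D\setminus D)\le C_1(x_d+1)$, for a large constant $C_1$. It has at most $C(j+1)n^{d-2}$ sites in $\cL_j$.

\begin{lemma}\label{lem:T}
Let $\cE$ lie above $\cL_i$, $i\ge0$, and let $x\in D\cap\cL_i$. Let $z$ be the site $x$, or a vertical or top face of $x$. Let $T(z)$ be the sum of $\Phi_\cE$ over the clusters in $D$ that contain $z$ and meet $\cL_0$. Let $A(z)$ be the total weight of the allowed one-site contours in $\cL_i$ that contain $z$. Then $|T(z)|\le(Cu)^{\kappa(i+1)}$. If $x$ is not in the rim, then
\[
T(z)=(1+O(u))A(z)\rho^i+O(u^2\rho^{i+1}).
\]
\end{lemma}

\begin{proof}
The clusters in question meet all of $\cL_0,\ldots,\cL_i$, so the first bound follows from $E\ge V$ and \eqref{eq:KP}. Now let $x$ be outside the rim. A cluster has diameter at most $CE(\X)$. So a cluster in $\widehat D$ that contains $z$ and leaves $D$ has energy at least $3\kappa(i+1)$, and we may replace $D$ by $\widehat D$.

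Every cluster other than a single one-site contour has energy at least $\kappa'\ge\kappa+2$. This settles the case $i=0$. For $i\ge1$, split at the highest cut layer $\cL_l$ with $1\le l\le i$. By \eqref{eq:factor},
\[
T(z)=\sum_{l=1}^iA_lt_l+O\big((Cu)^{\kappa+\kappa'i}\big),
\]
where $A_l$ is the total weight of the upper pieces and the last term accounts for clusters with no such cut layer. We have $A_i=A(z)+O(u^{\kappa+2})$ and $|A_l|\le(Cu)^{\kappa+\kappa'(i-l)}$. Lemma~\ref{lem:renewal} completes the proof.
\end{proof}

\begin{proposition}\label{prop:env}
For an environment of type \textup{(I)} with $P\cup D^c$ connected,
\[
\bigg|\log\frac{\mu_D^\cE(B)}{\mu_D^\Blue(B)}+\sum_{x\in S}\rho^{x_d}\bigg|
\le Cu\sum_{x\in S}\rho^{x_d}+Cu^2\sum_{x\in P\cap D}\rho^{x_d+1}+\sum_{x\in P\cap\mathrm{rim}}(Cu)^{\kappa x_d}.
\]
\end{proposition}

\begin{proof}
If we keep only the part of $\cE$ in $\cL_{\ge j}$, then $\Psi$ tends to $\Psi(\emptyset)$ as $j\to\infty$. So we may build $\cE$ layer by layer from the top. In each layer we first add the pins and then the sources, one at a time. Every intermediate stage is an environment.

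Pinning $x\in D$ changes $\Psi$ by $-T(x)$, and $A(x)=(q-1)u^{\kappa+2}$ because $x$ is not under a source. Making $x$ a source changes $\Psi$ by the change in $T(x-e_d)$. Here $A(x-e_d)$ goes from $(q-1)u^{\kappa+2}$ to $u^\kappa+(q-2)u^{\kappa+1}=(1+O(u))\rho$. Our order of construction ensures that Lemma~\ref{lem:T} applies at each step. Sum over the steps and use \eqref{eq:Psi}.
\end{proof}

\begin{corollary}\label{cor:layer}
For $D\in\{\Lambda^+,\cC\}$ and $1\le k\le n$,
\[
\log\frac{\mu_D^\Blue(B\mid\eta_{\cL_k})}{\mu_D^\Blue(B)}\le-(1-b_k-2\delta)|Q|\rho^k+n^{d-2}.
\]
\end{corollary}

\begin{proof}
By FKG, the left side only increases if we turn blue the sites of $\cL_k$ whose first coordinate is divisible by $L$. At least $(1-b_k-\delta)|Q|$ non-blue sites remain; condition also on their colors. The law below $\cL_k$ is now that of the environment with $P=\cL_k$ and with these sites as sources. Apply Proposition~\ref{prop:env}, noting that $Ck(Cu)^{\kappa k}\le1$.
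\end{proof}

\subsection{Identification of the rate}

\begin{proof}[\textbf{\emph{Proof of Proposition~\ref{prop:rate}}}]
By Lemma~\ref{lem:renewal}, the expansion follows once we show that
\begin{equation}\label{eq:rho}
\rho=e^{-m}.
\end{equation}
We work under $\mu^\Blue_{\Z^d}$. A character $\chi$ of $\Z_q$ satisfies $\chi(\sigma_x)=\prod_\gamma\chi(\gamma(x))$, so it can be absorbed into the contour weights. For nontrivial $\chi$, the mean of $\chi(\sigma_x)$ is $M=(q\theta-1)/(q-1)>0$. For nontrivial $\chi,\chi'$ the cluster expansion then gives
\[
\E[\chi(\sigma_x)\chi'(\sigma_y)]=M^2\exp\sum_\X\Phi(\X)\big(\chi(\X(x))-1\big)\big(\chi'(\X(y))-1\big).
\]
Take $x=ke_d$ and $y\in\cL_0$. The exponent is at most $4(Cu)^{\max\{\kappa k,|x-y|/C\}}$ in modulus. We linearize the exponential, and use $\eta_x=\frac1q\sum_\chi\chi(\sigma_x)$ and $\sum_\chi(\chi(a)-1)=-q\one_{\{a\ne0\}}$. With $g$ the third function in \eqref{eq:g}, this yields
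\[
\sum_{y\in\cL_0}\Cov(\eta_x,\eta_y)=M^2\sum_{\X:\,\X(x)\ne0}g(\X)\Phi(\X)+o(\rho^k).
\]
Split as in Lemma~\ref{lem:T}. Now every cluster has $E\ge V+2$, so $A_k=(q-1)u^{2d}(1+O(u))$ and $|A_l|\le(Cu)^{2d+\kappa'(k-l)}$. The sum over $\X$ is therefore $(1+O(u))(q-1)u^{2d}\rho^k$.

The covariances are nonnegative, so $\Cov(\eta_0,\eta_x)\le\rho^{k+o(k)}$, which gives $e^{-m}\le\rho$. The terms with $|y|>Ck$ sum to $o(\rho^k)$, so some $y$ has $\Cov(\eta_x,\eta_y)\ge\rho^{k+o(k)}$. By reflection in $\cL_0$ and Lemma~\ref{lem:three}, $\Cov(\eta_x,\eta_{-x})\ge\rho^{2k+o(k)}$. This proves \eqref{eq:rho}.

Let $d=3$, and exchange red and blue in the definition of $\xi$. Consider the event that a vertical segment of $k$ sites is non-blue while its $4k+2$ neighbors are blue. Its probability is $(q-1)u^{4k+2}(1+(q-2)u)^{k-1}$ times the probability that all $5k+2$ sites are blue. By FKG the latter is at least $\theta^{5k+2}$, and $\theta\ge1-Cu^6$. Hence $e^{-\xi}\ge u^4(1+(q-2)u)(1-Cu^6)^5$. Comparing with $\rho$ gives the bound on $m-\xi$.
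\end{proof}

\section{The rigid interface and the probability of a blue floor}\label{sec:dob}

This section proves two estimates for $\mu^h$: a large deviation bound for rising above height $h$, and a lower bound on $\mu^h(B)$. We express them through
\[
N=\kappa\beta|Q|^\alpha,\qquad\lambda_k=\frac{|Q|\rho^k}{N}=\frac{|Q|^{1/(d-1)}\rho^k}{\kappa\beta}.
\]

Under $\mu^h$ or $\mu^\fl$, extend $\sigma$ to $\Z^d$ by the boundary condition. Then $\partial\sigma$ has one infinite component, and $\sigma=\iota+\sum\gamma$. Here $\iota$ agrees with the boundary condition, $\partial\iota$ is the infinite component, and the contours $\gamma$ are called \emph{bubbles}. Let $|\iota|$ count the plaquettes of $\partial\iota$ bordering the domain. Given $\iota$, the bubbles form the contour gas restricted to contours that do not \emph{touch} $\partial\iota$, that is, have no plaquette equal or adjacent to one of $\partial\iota$. In particular, given $\iota$, any distinct contours are all present with probability at most $\prod u^{|\partial\gamma|}$.

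\subsection{Walls}
We use Dobrushin's walls~\cite{Dob}, decorated by clusters in the manner of~\cite{HKZ}. A standard device (see, e.g.,~\cite{IST}) makes the decorations positive. We have
\[
\mu^h(\iota)\propto u^{|\iota|}\exp\Big(-\sum_{\X\text{ touching }\partial\iota}\Phi(\X)\Big),
\]
where the clusters lie in $\cC$. For a plaquette $f$, let $c(f)$ be the sum of $|\Phi(\X)|$ over the clusters touching $f$. This is invariant under vertical translations. If $\X$ touches $j\ge1$ plaquettes of $\partial\iota$, put
\[
\psi(\X)=e^{j|\Phi(\X)|-\Phi(\X)}-1\in\big[0,\,CE(\X)|\Phi(\X)|\big].
\]
The exponential above equals $\prod_{f\in\partial\iota}e^{-c(f)}\prod_\X(1+\psi(\X))$. Call a plaquette of $\partial\iota$ \emph{excess} unless it is the lowest horizontal one in its column. Expanding the last product, we see that $\iota$ is the marginal of a pair $(\iota,\mathcal D)$ with weight
\begin{equation}\label{eq:decorated}
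\prod_{f\text{ excess}}ue^{-c(f)}\prod_{\X\in\mathcal D}\psi(\X),
\end{equation}
where $\mathcal D$ is a finite set of clusters touching $\partial\iota$.

Mark a column if its closure meets an excess plaquette or a plaquette of a cluster in $\mathcal D$. In an unmarked column $\iota$ is flat, that is, blue up to some height and red above it. It is flat at the same height in the $*$-neighbors of that column (those at $\ell^\infty$ distance one). A \emph{wall} $W$ consists of a $*$-connected component $A\subset\Z^{d-1}$ of marked columns, called its support, together with $\iota$ on the $*$-neighborhood $\bar A$ and the clusters over $A$. Walls are taken modulo vertical translation. Let $z(W)$ be the factor of \eqref{eq:decorated} belonging to $W$. Let $\fm(W)$ be the number of its excess plaquettes plus the energies of its clusters. For a bubble, put $\fm(\gamma)=|\partial\gamma|$ and $z(\gamma)=u^{\fm(\gamma)}$.

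\begin{lemma}\label{lem:walls}
The walls with $\fm(W)=k$ whose support contains a given column have total weight $z$ at most $(Cu)^k$. For every function $g\ge0$ on walls and bubbles,
\begin{equation}\label{eq:moment}
\log\E\exp\Big(\sum_{W\text{ present}}g(W)\Big)\le\sum_Wz(W)\big(e^{g(W)}-1\big).
\end{equation}
\end{lemma}

\begin{proof}
For each component of $\Z^{d-1}\setminus A$, its intersection with $\bar A$ is connected, because $A$ is finite and $*$-connected (see~\cite{Tim}). These columns are unmarked, so they share one height. It follows that the plaquettes of $\partial\iota$ over $\bar A$ form a connected set, of size at most $Ck$. So there are at most $C^k$ choices for $A$ and for $\iota$ on $\bar A$. Given these, the sets of clusters with total energy $j$ have total weight at most
\[
(C'u)^j\exp\sum_\X\psi(\X)(C'u)^{-E(\X)}\le(C'u)^je^{Ck},
\]
by \eqref{eq:KP}, for a large constant $C'$. This proves the first claim.

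To delete $W$, translate each finite component of $\Z^{d-1}\setminus A$ vertically, with its clusters, until its height next to $A$ matches that of the infinite component. Then make the columns of $A$ flat at this height and remove the clusters over $A$. The finite components lie in $Q$, so the boundary condition is respected. The new plaquette set is connected, and all other walls are unchanged. Given $W$, this map is injective and divides \eqref{eq:decorated} by $z(W)$. Hence any distinct walls and bubbles are all present with probability at most the product of their weights $z$. Expanding $\prod_W(1+(e^{g(W)}-1))$ gives \eqref{eq:moment}.
\end{proof}

\subsection{Large deviations above height \texorpdfstring{$h$}{h}}
Let $U$ be the set of sites joined to $\cL_{h+1}$ by a path of non-red sites in $\cL_{>h}$.

\begin{lemma}\label{lem:LD}
For all $a\in[0,1]$ we have $\mu^h(b_{h+1}\ge a)\le e^{-N(a^\alpha-\delta)}$. Moreover, $\mu^h\big(e^{\beta|U|/(4n)}\big)\le e^{n^{d-2}}$.
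\end{lemma}

\begin{proof}
Sums over $W$ here run over the walls and over the bubbles meeting $\cL_{h+1}$. For $x\in U$, let $F$ be the filled non-red cluster of $x$. Its boundary is connected, so it lies in $\partial\iota$ or in one bubble meeting $\cL_{h+1}$. The component of $x$ in $F\cap\cL_{x_d}$ is finite, and its outer boundary in that layer is connected. Thus $x$ is surrounded within its layer by the vertical plaquettes of a single $W$.

A finite set $A\subset\Z^{d-1}$ has at least $\kappa|A|^\alpha$ boundary edges, and each row of $Q$ has at most $2n$ sites. Summing over layers, we obtain
\[
|Q|b_{h+1}\le|U|\le\sum_{W\text{ present}}\vol(W),\qquad\vol(W):=\min\big\{(\fm(W)/\kappa)^{1/\alpha},\,2n\,\fm(W)\big\}.
\]
Let $s=\beta-\sqrt\beta$. If $0\le g\le\min\{\fm,C\fm^2/n\}$, then Lemma~\ref{lem:walls} gives
\[
\log\E e^{s\sum g(W)}\le\frac{C\beta}n\sum_Wz(W)\fm(W)^2e^{s\fm(W)}\le C\beta e^{-\sqrt\beta}n^{d-2}\le n^{d-2}.
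\]
As $1/\alpha\le2$, the choice $g=\vol/(2n)$ proves the second claim. For the first we may assume $a^\alpha>\delta$. Put $v=a|Q|$ and $g=\kappa v^{\alpha-1}\min\{\vol,v\}$, which is also of the required form. On $\{b_{h+1}\ge a\}$ we have $\sum g(W)\ge\kappa v^\alpha=Na^\alpha/\beta$. Markov's inequality finishes the proof.
\end{proof}

\subsection{Lower bounding the probability of a blue floor}
Revealing the whole interface would separate the repulsion from the attraction and lose the cancellation between them. We therefore stop revealing wherever a downward spike becomes thin.

A non-blue site is \emph{thick} if it has a non-blue neighbor in its own layer, and \emph{thin} otherwise. Let $\cK$ be the set of sites reachable from the red boundary by a non-blue path whose downward steps all start at thick sites. The set $\cK$ is a decreasing function of $\eta$.

\begin{lemma}\label{lem:thick}
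For $k\ge0$ and $x\in\cL_{h-k}$ we have $\mu^h(x\in\cK)\le(Cu)^{\kappa+\kappa'k}$. For $k=0$ this probability is at most $(1+Cu)u^\kappa$.
\end{lemma}

\begin{proof}
Say that a wall \emph{encloses} a column if its support meets every infinite path of columns starting there. Such a support comes within distance $C\fm(W)$ of the column. Let $\fm_x$ be the sum of $\fm(W)$ over the walls enclosing the column of $x$. Applying \eqref{eq:moment} with $g=(\beta-C)\fm$ on these walls gives $\P(\fm_x\ge r)\le(Cu)^r$. We claim that $x\in\cK$ implies $\fm_x\ge\kappa+\kappa'k$.

Let $F$ be the filled non-blue cluster of the red boundary. Its boundary lies in $\partial\iota$. Take a path to $x$ as in the definition of $\cK$, starting far from $\cC$, and let $y$ be its last site in an unmarked column. Either $y=x$, or the rest of the path lies over the support $A$ of one wall.

Fix $j$ with $x_d<j\le h$. If $j\ge y_d$, let $v_j$ be the site of $\cL_j$ in the column of $y$. This column is unmarked, so $v_j$ and its horizontal neighbors lie in $F$. If $j<y_d$, let $v_j$ be a thick site from which the path steps down out of $\cL_j$ after visiting $y$. In both cases the component of $v_j$ in $F\cap\cL_j$ is finite and has at least two sites. Its outer boundary consists of at least $\kappa'$ vertical plaquettes of a single wall, which encloses the column of $v_j$.

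This wall also encloses the column of $x$. That is clear if $y=x$ or if its support is $A$. Otherwise its support misses the connected set $\bar A$, which contains both columns. In the same way, the layer of $x$ contributes at least $\kappa$ plaquettes. The claim follows.

Finally, suppose $k=0$, $x\in\cK$ and $\fm_x=\kappa$. Then the only enclosing wall is the undecorated red unit spike pointing down at $x$, and it has $z(W)\le u^\kappa$.
\end{proof}

\begin{proposition}\label{prop:floor}
For all large $h$, $\displaystyle\log\frac{\mu_\cC^\Blue(B)}{\mu^h(B)}\le(1+\delta)|Q|\rho^{h+1}+n^{d-2}$.
\end{proposition}

\begin{proof}
The event $\cG=\{\cK\cap\cL_1=\emptyset\}$ is increasing. By FKG and Lemma~\ref{lem:thick}, for large $h$,
\[
-\log\mu^h(\cG)\le2|Q|(Cu)^{\kappa+\kappa'(h-1)}\le u|Q|\rho^{h+1}.
\]
Let $P$ consist of $\cK$ and the sites reachable from it by one permitted step. Specifying $\cK$ and its colors is the same as specifying these colors and requiring $P\setminus\cK$ to be blue. A site outside $P$ can be adjacent to $\cK$ only by lying directly under a thin site. Let $S$ be the set of thin sites of $\cK$ whose lower neighbor is not in $P$. The horizontal neighbors of these sites are pinned and blue. So on $\cG$, the conditional law on $\cC\setminus P$ is $\mu_\cC^\cE$ for an environment of type (I), with $P\cup\cC^c$ connected. By Jensen's inequality and Proposition~\ref{prop:env}, the quantity to be bounded is at most $-\log\mu^h(\cG)$ plus
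\[
\E\bigg[(1+Cu)\sum_{x\in S}\rho^{x_d}+Cu^2\sum_{x\in P\cap\cC}\rho^{x_d+1}+\sum_{x\in P\cap\mathrm{rim}}(Cu)^{\kappa x_d}\ \bigg|\ \cG\bigg].
\]
By FKG, the bounds of Lemma~\ref{lem:thick} remain valid given $\cG$.

Consider the first sum, per column of $Q$. The layer $\cL_h$ contributes at most $(1+Cu)\rho^{h+1}$. The lower layers contribute at most $\sum_{k\ge1}(Cu)^{\kappa+\kappa'k}\rho^{h-k}\le Cu^2\rho^{h+1}$. Recoloring a thin site blue preserves $\cG$ and lowers the number of disagreeing edges by at least $\kappa-2\ge2$. So a site is thin with conditional probability at most $qu^2$, and the layers above $\cL_h$ also contribute at most $Cu^2\rho^{h+1}$.

For $k\ge1$, a site of $\cL_{h-k}$ belongs to $P$ with conditional probability at most $(Cu)^{\kappa+\kappa'(k-1)}$. So the second term is at most $Cu^2|Q|\rho^{h+1}$. The third is at most $Cn^{d-2}\sum_{j\ge1}j(Cu)^{\kappa\max\{j,h\}}\le n^{d-2}$.
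\end{proof}

\section{Concentration on a single height}\label{sec:single}

We now show that the interface has a single height, and locate the transitions up to a factor $1\pm\epsilon$. Fix $\epsilon>0$, small in terms of $d$, and set
\[
\epsilon'=\tfrac12\min_{\epsilon\le a\le1-\epsilon}(a^\alpha-a)\le\epsilon/2,\qquad\delta=\epsilon'\epsilon^2/32 .
\]
From now on $\beta$ is large in terms of $d,q,\epsilon$, and $n$ is large in terms of $\beta$.

\begin{lemma}\label{lem:area}
We have $R_{n+1}\le(Cu)^{|Q|}$. With $\mu^\fl$-probability at least $1-e^{-\epsilon|Q|/2}$,
\begin{equation}\label{eq:few}
|\iota|\le(1+\epsilon)|Q|,\qquad\text{and}\qquad\sum_{\text{bubbles }\gamma\text{ meeting }\cL_k}|\partial\gamma|\le\epsilon|Q|\quad\text{for all }k.
\end{equation}
\end{lemma}

\begin{proof}
Each $\iota$ contributes at most $u^{|\iota|}$ to $R_M$. We always have $|\iota|\ge|Q|$, and at most $C^j$ choices of $\iota$ have $|\iota|=j$. This gives the first claim. With \eqref{eq:R}, it also gives $\mu^\fl(|\iota|>(1+\epsilon)|Q|)\le(Cu^\epsilon)^{|Q|}$. The sum in \eqref{eq:few} has exponential moment at most $e^{Cu|Q|}$, as in \eqref{eq:moment}. Conclude by Markov's inequality and a union bound over $k$.
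\end{proof}

On the event \eqref{eq:few}, bubbles cover at most $\epsilon|Q|$ sites of any layer. Also, at most $\epsilon|Q|$ columns contain two horizontal plaquettes of $\partial\iota$. So each layer has at most $2\epsilon|Q|$ sites that are neither blue nor red.

\begin{lemma}\label{lem:upper}
If $k\le n$ and $\lambda_k\le1$, then for all $a\in[0,1]$,
\[
\mu^\fl(b_k\ge a)\le\exp\big(-N[(1-\lambda_k)a^\alpha-6\delta]\big).
\]
The same holds for the box of height $n+1$.
\end{lemma}

\begin{proof}
By monotonicity it suffices to bound $\mu^{k-1}(b_k\ge a\mid B)$. By Lemma~\ref{lem:mono}(a),(b), we have $\mu^{k-1}(B\mid\eta_{\cL_k})\le\mu_\cC^\Blue(B\mid\eta_{\cL_k})$. Combining Lemma~\ref{lem:LD}, Corollary~\ref{cor:layer} and Proposition~\ref{prop:floor},
\begin{align*}
\tfrac1N\log\mu^{k-1}(b_k=a\mid B)&\le-(a^\alpha-\delta)-\lambda_k(1-a-2\delta)+(1+\delta)\lambda_k+\delta\\
&\le-(1-\lambda_k)a^\alpha+5\delta .
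\end{align*}
Sum over the at most $|Q|+1$ values of $b_k$.
\end{proof}

Let $\bar n_h=\kappa\beta e^{mh}$. By \eqref{eq:rho}, the cube has $\lambda_h=n/\bar n_h$. Let $\cH_h$ be the event that \eqref{eq:few} holds, $b_h\ge1-\epsilon$ and $b_{h+1}\le\epsilon$.

\begin{proposition}\label{prop:single}
There exists $c=c(\epsilon,d)>0$ such that the following holds for all large $h$.
\begin{enumerate}[(a)]
\item If $(1+\epsilon)\bar n_h\le n\le(1-\epsilon)\bar n_{h+1}$, then $\mu_n^\fl(\cH_h)\ge1-e^{-c\beta n^{d-2}}$.
\item If $\bar n_h/2\le n\le2\bar n_h$, then $\mu_n^\fl(\cH_{h-1}\cup\cH_h)\ge1-e^{-c\beta n^{d-2}}$.
\end{enumerate}
\end{proposition}

\begin{proof}
We show that for $|k-h|\le1$, each of the following fails with probability at most $(|Q|+1)e^{-\epsilon\epsilon'N/2}$:
\begin{enumerate}[(i)]
\item if $\lambda_k\le1-\epsilon'$, then $b_k<\epsilon$;
\item if $\lambda_k\ge1-\epsilon'$, then $b_k\notin[\epsilon,1-\epsilon]$;
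\item if $\lambda_k\ge1+\epsilon'$, then $b_k>1-\epsilon$.
\end{enumerate}
Together with Lemma~\ref{lem:area}, these imply (a) and (b). Statement (i) is immediate from Lemma~\ref{lem:upper}.

For the cube $\beta|\partial Q|=N$, so Lemmas~\ref{lem:lift} and~\ref{lem:area} give $\nu^\Blue(B)/\nu^\fl(B)\le e^{N+Cn^{d-2}}$. Also $\nu^\fl(B\mid\eta_{\cL_k})\le\nu^\Blue(B\mid\eta_{\cL_k})$. Hence, by Corollary~\ref{cor:layer},
\[
\mu^\fl(b_k=a)=\nu^\fl(b_k=a\mid B)\le\nu^\fl(b_k\ge a)\exp\big(N[1+\delta-\lambda_k(1-a-2\delta)]\big).
\]
Let $a\le1-\epsilon$. If $\lambda_k>4/\epsilon$, the bracket is at most $-\frac12$ and we are done. Otherwise $\lambda_{k+1}\le\delta$. Now $\nu^\fl$ is the floor measure of height $n+1$ moved down by one layer. So Lemma~\ref{lem:upper}, at level $k+1$, gives $\nu^\fl(b_k\ge a)\le e^{-N(a^\alpha-7\delta)}$. Therefore
\[
\tfrac1N\log\mu^\fl(b_k=a)\le-(a^\alpha-a)-(\lambda_k-1)(1-a)+16\delta/\epsilon .
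\]
The first two terms sum to at most $-\epsilon'$ for the values of $a$ excluded in (ii), and to at most $-\epsilon\epsilon'$ for those excluded in (iii). The last term equals $\epsilon\epsilon'/2$.
\end{proof}

On $\cH_h$, in at least $(1-4\epsilon)|Q|$ columns $\iota$ is blue in $\cL_h$ and non-blue in $\cL_{h+1}$. So at most $5\epsilon|Q|$ of the plaquettes counted by $|\iota|$ have height other than $h$. The boundaries of the two filled clusters defining $\cI_\Blue$ and $\cI_\Red$ are connected and infinite, hence contained in $\partial\iota$. Thus
\begin{equation}\label{eq:HF}
\cH_h\subset\cF_h,\quad\text{with $5\epsilon$ in place of $\epsilon$ in the definition of $\cF_h$.}
\end{equation}

\section{The critical window}\label{sec:window}

It remains to show that the passage from $\cH_{h-1}$ to $\cH_h$ is abrupt. Throughout this section $\bar n_h/2\le n\le2\bar n_h$. We first show that away from $\cL_h$ the configuration is close to a flat interface plus bulk noise, even under a rare conditioning. This lets us glue boxes of different lengths, after which convexity finishes the proof.

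\subsection{Few plaquettes lie below height \texorpdfstring{$h-1$}{h-1}}
Let $\vartheta\le Cu$ be the probability that two neighbors have different colors under $\mu_{\Z^d}^\Blue$.

\begin{lemma}\label{lem:edges}
Let $Y$ be a set of edges as in Definition~\ref{def:env}\textup{(II)}, with lowest endpoints in $\Lambda\cap\cL_i$ and outside the rim of $\Lambda^+$. Let $Y^*$ be the set of dual plaquettes. For every nonempty event $A$,
\[
\mu^\fl\big(|Y^*\cap\partial\sigma|\ \big|\ A\big)\le\vartheta|Y|+\frac{C\big(\beta n^{d-2}-\log\mu^\fl(A)\big)}{u\rho^{i+1}}.
\]
\end{lemma}

\begin{proof}
Let $\pi$ be the wired random-cluster measure on $\Lambda^+$, with $p=1-u$. Let $\mathfrak D$ be the decreasing event that no open path joins the bottom face to another face. Then $\pi$ is coupled to $\nu^\Blue$, and $\pi(\cdot\mid\mathfrak D)$ to $\nu^\fl$. Let $B'$ be the event that all edges going down from $Q\times\{0\}$ are open. Given the colors, its probability is $p^{|Q|}\one_B$.

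Let $\omega_Y$ be the states of the edges of $Y$, let $X$ count the open ones, and put $J=\frac12u\rho^{i+1}$. By \eqref{eq:Psi}, opening a closed edge of $Y$ with dual plaquette $z$ increases $\log\pi(B'\mid\omega_Y)$ by $T(z)$. Here $A(z)\ge u^{\kappa+1}$, so $T(z)\ge J$ by Lemma~\ref{lem:T}. Thus $G=\pi(B'\mid\omega_Y)e^{-JX}$ is increasing. By FKG, used first conditionally on $\omega_Y$, and by Jensen's inequality,
\[
\pi\big(\one_{\mathfrak D\cap B'}\,e^{-JX}\big)\le\pi(\one_{\mathfrak D}G)\le\pi(\mathfrak D)\pi(G),\qquad\pi(B')=\pi(Ge^{JX})\ge\pi(G)e^{J\pi(X)}.
\]
Combining these with Lemma~\ref{lem:lift},
\[
\pi\big(e^{J(\pi(X)-X)}\ \big|\ \mathfrak D\cap B'\big)\le\frac{\pi(B')}{\pi(B'\mid\mathfrak D)}=\frac{\nu^\Blue(B)}{\nu^\fl(B)}\le e^{C\beta n^{d-2}}.
\]
Given $\mathfrak D\cap B'$, the colors have law $\mu^\fl$, and $\E[X\mid\sigma]=p(|Y|-|Y^*\cap\partial\sigma|)$. By monotonicity of wired measures, $\pi(X)\ge p(1-\vartheta)|Y|$. Restrict the expectation to $A$ and apply Jensen's inequality once more.
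\end{proof}

\subsection{Coupling to a flat interface}
Let $\iota^0$ be the coloring that is blue on $\cL_{<h}$ and red on $\cL_{\ge h}$.

\begin{proposition}\label{prop:couple}
Let $A$ be an increasing event of the set of red sites in $\cL_h$, with $\mu^\fl(A)\ge e^{-5\beta n^{d-2}}$. There is a coupling of $\sigma\sim\mu^\fl(\cdot\mid A)$ and $\zeta\sim\mu^\Blue_{\Z^d}$ such that
\[
\E\big|\{y\in\Lambda\setminus\cL_h:\ \sigma_y\ne\iota^0_y+\zeta_y\}\big|\le\epsilon n^{d-1}.
\]
\end{proposition}

\begin{proof}
In this proof $\E$ and $\P$ are conditional on $A$.

\smallskip\noindent\emph{Step 1: the bubbles.}
Let $\hat\iota$ be the sum of $\iota$ and the bubbles meeting $\cL_h$. It agrees with $\sigma$ on $\cL_h$, so it determines $A$. Let $\Sigma$ consist of the plaquettes of $\partial\hat\iota$ bordering $\Lambda$, the boundary plaquettes of $\Lambda$, and the faces of $Q\times\{h\}$. By Lemma~\ref{lem:area}, $\E|\Sigma|\le Cn^{d-1}$. Given $\hat\iota$, the remaining bubbles form a contour gas $\Gamma$, in which a contour is forbidden if it leaves $\Lambda$, meets $\cL_h$, or touches $\partial\hat\iota$.

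We use van den Berg's exchange argument~\cite{vdB}. Let $\Gamma'$ be an independent unrestricted gas, in a box that we then send to $\Z^d$. Exchange $\Gamma$ and $\Gamma'$ on every component of the incompatibility graph of their union that has no forbidden contour. This is a weight-preserving involution. So the sum $\zeta$ of the new second family has law $\mu_{\Z^d}^\Blue$ and is independent of $\hat\iota$. If $\sigma_y\ne\hat\iota_y+\zeta_y$, then a chain of distinct, successively incompatible contours of $\Gamma\cup\Gamma'$ leads from $y$ to a forbidden contour. A given chain is present with probability at most $\prod2u^{|\partial\gamma|}$. Hence
\begin{equation}\label{eq:couple}
\P(\sigma_y\ne\hat\iota_y+\zeta_y\mid\hat\iota)\le Cu\,e^{-\dist(y,\Sigma)}\qquad(y\in\Lambda).
\end{equation}
In particular, the expected number of such sites is at most $Cun^{d-1}$.

It remains to count the sites of $\Lambda$ where $\hat\iota\ne\iota^0$. Let $V_1,V_2,V_3$ be their numbers in the layers $k\le h/2$, $h/2<k<h$ and $k>h$, respectively. Given $\hat\iota$, the probability that $\hat\iota_y+\zeta_y=\iota^0_y$ is $\theta$ if $\hat\iota_y=\iota^0_y$, and at most $\theta-\frac12$ otherwise. So for any $\Lambda'\subset\Lambda$,
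\begin{equation}\label{eq:convert}
\tfrac12\E|\{y\in\Lambda':\hat\iota_y\ne\iota_y^0\}|\le\sum_{y\in\Lambda'}\big(\theta-\P(\sigma_y=\iota^0_y)\big)+Cun^{d-1}.
\end{equation}

\smallskip\noindent\emph{Step 2: the low layers.}
Apply Theorem~\ref{thm:all} with $m/4$ in place of $\epsilon$ and with $x=n^{-1/4}$. Except with $\mu^\fl$-probability $\exp(-n^{d-2+1/9})$, we have $b_k\ge\theta-n^{-1/4}$ for all $k\le h/2$. This probability is negligible compared with $\mu^\fl(A)$. So \eqref{eq:convert} gives $\E V_1\le Cun^{d-1}$.

\smallskip\noindent\emph{Step 3: the middle layers.}
If $f$ is dual to an edge with lowest endpoint in $\cL_i$, put $w(f)=\max\{0,\min\{i,h-1-i\}\}$. Let $\mathsf S=\sum_{f\in\partial\hat\iota}w(f)$. Up to $O(hn^{d-2})$ edges meeting the rim, the edges with a given $i<h$ split into $2d-1$ sets to which Lemma~\ref{lem:edges} applies. Since $\beta n^{d-2}\le Cn^{d-1}\rho^h$, summing over the plaquettes bordering $\Lambda$ gives
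\[
\sum_fw(f)\big(\P(f\in\partial\sigma)-\vartheta\big)\le\frac{Cn^{d-1}}u\sum_{j\ge1}j\rho^j+Ch^3n^{d-2}\le Cun^{d-1}.
\]
Given $\hat\iota$, a plaquette $f$ lies in $\partial(\hat\iota+\zeta)$ with probability at least $\vartheta+\frac12\one_{\{f\in\partial\hat\iota\}}$. The weight $w$ is Lipschitz. So by \eqref{eq:couple}, replacing $\sigma$ by $\hat\iota+\zeta$ changes the left side by at most
\[
Cu\,\E\sum_{f\in\Sigma}(1+w(f))+Ch^2n^{d-2}\le Cu(\E\mathsf S+n^{d-1}).
\]
It follows that $\E\mathsf S\le Cun^{d-1}$.

Consider a site counted by $V_2$. Either $\hat\iota$ is non-blue in its column throughout the layers between $h/4$ and $h/2$, or there is a horizontal plaquette $f\in\partial\hat\iota$ under it at some height $i\ge h/4$. Such a plaquette accounts for at most $h-1-i\le3w(f)$ sites. Thus $V_2\le3V_1+3\mathsf S$, and $\E V_2\le Cun^{d-1}$.

\smallskip\noindent\emph{Step 4: the high layers.}
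Let $U$ be as in Lemma~\ref{lem:LD}. Given $U$ and the colors in $\cL_{\le h}$, the rest of $\Lambda\cap\cL_{>h}$ has a red boundary condition, so each of its sites is red with probability at least $\theta$. Thus \eqref{eq:convert} gives $\E V_3\le2\E|U|+Cun^{d-1}$. Since $|U|$ is decreasing in the red set, FKG and monotonicity give
\[
\E|U|\le\mu^\fl(|U|)\le\mu^h\big(|U|\ \big|\ B\big).
\]
By Lemma~\ref{lem:mono}(d), Corollary~\ref{cor:layer} and Proposition~\ref{prop:floor},
\[
\frac{\mu^h(B\mid\sigma_{\cL_{>h}})}{\mu^h(B)}\le\frac{\mu_\cC^\Blue(B\mid b_{h+1}=1)}{\mu^h(B)}\le\exp\big(2|Q|\rho^{h+1}+2n^{d-2}\big)\le e^{3n^{d-2}}.
\]
Lemma~\ref{lem:LD} and Jensen's inequality now give $\E|U|\le16n^{d-1}/\beta$.

Altogether, the expected number of disagreements is at most $C(u+1/\beta)n^{d-1}\le\epsilon n^{d-1}$.
\end{proof}

\subsection{Gluing boxes of different lengths}
Assume now that $|n/\bar n_h-1|\le\epsilon$, and let $j=\lfloor n/6\rfloor$. We vary the length $\ell$ of the box, and write $\mu_{(\ell)}$ and $Z(\ell)$ for its floor measure and partition function. A \emph{slice} of the box is the set of its sites with a given first coordinate. The two \emph{end blocks} are the parts of $\cL_h$ in the first $2j$ and the last $2j$ slices. Define
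\begin{align*}
A^+&=\{\text{each end block is at least half blue}\},\\
A^-&=\{\text{each end block has at most $4\epsilon n^{d-1}$ non-red sites}\},
\end{align*}
and let $P^\pm_\ell=\mu_{(\ell)}(A^\pm)$. For $\ell=n-j$, the value of $\lambda_h$ is smaller than $1$ by a margin depending only on $d$, and $A^+$ forces $b_h\ge\frac13$. So Lemma~\ref{lem:upper} gives, for some $c_0=c_0(d)>0$,
\begin{equation}\label{eq:short}
P^+_{n-j}\le e^{-c_0\beta n^{d-2}},\qquad\mu_{(n-j)}(b_h\ge\epsilon)=o(1).
\end{equation}

\begin{lemma}\label{lem:glue}
We have $P^-_{n+j}\,Z(n+j)\,Z(n-j)\le Z(n)^2\exp(300\,\epsilon\beta n^{d-2})$.
\end{lemma}

\begin{proof}
Let $\Xi_i(\tau)$ be the partition function of the last $i$ slices of a box, given that the preceding slice is colored $\tau$. For $j<t\le2j$ put
\[
\phi_t(\tau)=\log\Xi_{n-t}(\tau)-\log\Xi_{n+j-t}(\tau).
\]
Changing one color of $\tau$ changes $\phi_t$ by at most $2\beta$. Writing $\sigma^t$ for the coloring of slice $t$,
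\[
\frac{Z(n)}{Z(n+j)}=\mu_{(n+j)}\big(e^{\phi_t(\sigma^t)}\big),\qquad\frac{Z(n)}{Z(n-j)}=\mu_{(n-j)}\big(e^{-\phi_t(\sigma^{t-j})}\big).
\]
Restrict the first expectation to an event $A$ and apply Jensen's inequality to both:
\begin{equation}\label{eq:glue}
\log\frac{\mu_{(n+j)}(A)\,Z(n+j)Z(n-j)}{Z(n)^2}\le\mu_{(n-j)}\big(\phi_t(\sigma^{t-j})\big)-\mu_{(n+j)}\big(\phi_t(\sigma^t)\mid A\big).
\end{equation}
Let $A$ be as in Proposition~\ref{prop:couple}, and couple both measures on the right to $\iota^0+\zeta$. All slices of $\iota^0+\zeta$ have the same law. Averaging over $t$, we bound the left side of \eqref{eq:glue} by $(2\beta/j)(2\epsilon n^{d-1}+H)$. Here $H$ is the expected number of disagreements in $\cL_h$, over the $j$ slices used in each of the two boxes.

First let $A$ be the sure event. Since $H\le2jn^{d-2}$, we get $Z(n+j)Z(n-j)\le Z(n)^2e^{5\beta n^{d-2}}$. This proves the lemma if $P^-_{n+j}<e^{-5\beta n^{d-2}}$.

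Otherwise we may take $A=A^-$. A disagreement at $y\in\cL_h$ requires that $\sigma_y$ is not red or that $\zeta_y\ne0$. In the longer box, the slices used contain at most $4\epsilon n^{d-1}$ non-red sites of $\cL_h$, by the definition of $A^-$. In the shorter box the same bound holds in expectation, by \eqref{eq:short} and the remark after Lemma~\ref{lem:area}. So $H\le9\epsilon n^{d-1}$, and the lemma follows.
\end{proof}

\subsection{Convexity in the length of the box}

\begin{lemma}\label{lem:step}
If $|n/\bar n_h-1|\le\epsilon$ and $P_n^+,P_n^-\ge e^{-\epsilon\beta n^{d-2}}$, then
\[
\frac{P^+_{n+1}}{P^-_{n+1}}\ge e^{3c_0\beta n^{d-3}}\,\frac{P_n^+}{P_n^-}.
\]
\end{lemma}

\begin{proof}
Let $\mathsf T$ be the symmetric transfer matrix from one slice to the next. Up to the same positive diagonal factor on both sides, it is a tensor power of the $q\times q$ matrix with diagonal entries $1$ and off-diagonal entries $u$. Hence it is positive definite. Each of $A^\pm$ imposes mirror-image conditions on the two ends. So $Z(\ell)P_\ell^\pm=\langle v_\pm,\mathsf T^{\ell-4j+1}v_\pm\rangle$ for $\ell\ge4j$, with vectors $v_\pm$ that do not depend on $\ell$. By the spectral theorem, $f_\pm(\ell)=\log(Z(\ell)P_\ell^\pm)$ is convex. Therefore
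\begin{align*}
j\log\frac{P^+_{n+1}P_n^-}{P^-_{n+1}P_n^+}&\ge\big[f_+(n)-f_+(n-j)\big]-\big[f_-(n+j)-f_-(n)\big]\\
&=\log(P_n^+P_n^-)-\log P^+_{n-j}-\log\frac{P^-_{n+j}Z(n+j)Z(n-j)}{Z(n)^2}.
\end{align*}
By \eqref{eq:short} and Lemma~\ref{lem:glue}, this is at least $(c_0-302\epsilon)\beta n^{d-2}\ge\frac12c_0\beta n^{d-2}$.
\end{proof}

\begin{proof}[\textbf{\emph{Proof of Theorem~\ref{thm:main}}}]
By \eqref{eq:HF}, after decreasing $\epsilon$ it suffices to prove the theorem with $\cH_h$ in place of $\cF_h$. Proposition~\ref{prop:single}(a) covers the range $2\bar n_h\le n\le\bar n_{h+1}/2$, since $r\le n$. So fix $h$, write $\bar n=\bar n_h$, and let $\bar n/2\le n\le2\bar n$. Put
\[
p_n=\mu_n^\fl(\cH_h),\qquad x_n=\log\frac{p_n}{1-p_n},\qquad g=c_0\beta(\bar n/2)^{d-3},\qquad X=c_1\beta\bar n^{d-2}.
\]
Here $c_1\le2^{-d}\epsilon$ is chosen so that $\varsigma=e^{-2X}$ bounds the exceptional probabilities in Proposition~\ref{prop:single} throughout this range. We record three facts.

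\begin{enumerate}[(1)]
\item We have $x_n\le-X$ for $n\le(1-\epsilon)\bar n$, and $x_n\ge X$ for $n\ge(1+\epsilon)\bar n$. This is Proposition~\ref{prop:single}(a), as $\cH_{h-1}$ and $\cH_h$ are disjoint.

\item If $n\le n'$, then $p_{n'}\ge p_n-\varsigma$. Indeed, the number of blue sites in $\cL_h$ increases stochastically with the box, and having $(1-\epsilon)n^{d-1}$ of them excludes $\cH_{h-1}$ in $\Lambda_{n'}$. In particular, $x_n\ge X$ implies $x_{n'}\ge X-1$.

\item If $|x_n|<X$, then $x_{n+1}\ge\min\{X,x_n+g\}$.
\end{enumerate}

To prove (3), note that in either cube $\Lambda_n$ or $\Lambda_{n+1}$, the event $\cH_h$ implies $A^+$ and excludes $A^-$, while $\cH_{h-1}$ does the opposite. In $\Lambda_{n+1}$ we use the end blocks of the box of length $n+1$, which is contained in that cube. The event $A^+$ is increasing in the blue set and $A^-$ is increasing in the red set. So monotonicity gives
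\[
P_n^+\ge p_n,\quad 1-p_n-\varsigma\le P_n^-\le1-p_n,\quad P_{n+1}^+\le p_{n+1}+\varsigma,\quad P^-_{n+1}\ge1-p_{n+1}-\varsigma .
\]
By (1) and the choice of $c_1$, Lemma~\ref{lem:step} applies. If $x_{n+1}<X$, then by (2) both $p_{n+1}$ and $1-p_{n+1}$ are much larger than $\varsigma$. The lemma then yields $x_{n+1}\ge x_n+3g-o(1)$, which proves (3).

Let $n_h$ be the least $n$ in our range with $x_n\ge-g/2$. By (1), $(1-\epsilon)\bar n\le n_h\le(1+\epsilon)\bar n+1$. Using (3) forward and backward from $n_h$, together with (2), we obtain for all $r\ge1$ within the range
\[
x_{n_h+r}\ge\min\{X-1,\,(r-\tfrac12)g\},\qquad x_{n_h-r}\le-\min\{X,\,(r-\tfrac12)g\}.
\]
Now $\mu_n^\fl(\cH_h^c)\le e^{-x_n}$ and $\mu_n^\fl(\cH_{h-1}^c)\le e^{x_n}+\varsigma$. This gives the second assertion of the theorem on both sides of $n_h$. The third is Proposition~\ref{prop:single}(b).
\end{proof}

\end{document}
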